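\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\wto}{\rightharpoonup}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Mass-critical gKdV above the ground state mass]{On the mass-critical generalized KdV equation above the mass of the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Killip, Kwon, Shao, and Visan reduced the scattering problem for
$$(\partial_t+\partial_{xxx})u=-\partial_x(u^5)$$
below the mass $M(Q)$ of the ground state to three kinds of almost periodic solution: self-similar solutions, frequency cascades, and soliton-like solutions. We prove that the first kind does not exist at any mass, that the other two are always smooth, and that there are no cascades of mass at most $2M(Q)$. We deduce that every non-scattering $L^2$ solution of mass less than $\sqrt{6/5}\,M(Q)$ converges weakly, modulo symmetries and along a sequence of times, to a smooth soliton-like solution. This range of masses is optimal. We also show that $Q$ is a blowup profile of every $H^1$ solution of mass at most $2M(Q)$ that blows up in finite time.
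\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of the focusing mass-critical generalized Korteweg--de Vries (gKdV) equation
\begin{equation}\label{gKdV}
(\partial_t+\partial_{xxx})u=-\partial_x(u^5),\qquad u(0)=u_0\in L^2_x(\R).
\end{equation}
The flow conserves the mass and, for $H^1_x$ data, the energy:
$$
M(u):=\int_\R u^2\,dx,\qquad E(u):=\int_\R \tfrac12u_x^2-\tfrac16u^6\,dx .
$$
The equation is invariant under the reflection $u(t,x)\mapsto u(-t,-x)$ and, after rescaling time, under the group $G$ of unitary maps $f\mapsto\lambda^{-1/2}f((\cdot-x_0)/\lambda)$. For a spacetime region $\Gamma$ we write
$$
\|u\|_{S(\Gamma)}:=\|1_\Gamma u\|_{L^5_xL^{10}_t},
$$
and we abbreviate $S(J\times\R)$ to $S(J)$.

\begin{definition}[Solutions and blowup]
A \emph{solution} with lifespan $I$ is a function that lies in $C^0_tL^2_x\cap S(J)$ for each compact $J\subset I$ and satisfies \eqref{gKdV} in Duhamel form. It \emph{blows up forward in time} if $\|u\|_{S([t_0,\sup I))}=\infty$ for $t_0\in I$. Backward blowup is defined likewise.
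\end{definition}

By Kenig, Ponce, and Vega \cite{KPV}, each $u_0\in L^2_x$ launches a unique maximal-lifespan solution, which retains any Sobolev regularity of $u_0$. In each time direction, this solution either blows up or is global and scatters.

The ground state $Q(x)=3^{1/4}\cosh^{-1/2}(2x)$ has mass $M(Q)=\sqrt3\,\pi/2$. By a \emph{soliton} we mean $\pm Q(x-t)$, up to translation and scaling. We will use the sharp Gagliardo--Nirenberg inequality \cite{W},
\begin{equation}\label{GN}
\|f\|_6^6\le 3\bigl(M(f)/M(Q)\bigr)^2\|f'\|_2^2 .
\end{equation}
It shows that a nonzero $f\in H^1_x$ with $E(f)\le0$ has $M(f)\ge M(Q)$. Equality holds only when $f=\pm gQ$ with $g\in G$.

\begin{definition}[Almost periodic solutions, \cite{KKSV}]
A nonzero maximal-lifespan solution $u:I\times\R\to\R$ is \emph{almost periodic} if there are $N:I\to(0,\infty)$ and $x:I\to\R$ for which
$$
\bigl\{N(t)^{-1/2}u\bigl(t,x(t)+\cdot/N(t)\bigr):t\in I\bigr\}
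$$
is precompact in $L^2_x$. Such a solution is
\begin{itemize}
\item[I.] \emph{soliton-like} if $I=\R$ and one can take $N\equiv1$;
\item[II.] a \emph{cascade} if $I=\R$, $N$ is bounded, and $\liminf_{t\to\pm\infty}N(t)=0$;
\item[III.] \emph{self-similar} if $I=(0,\infty)$ and one can take $N(t)=t^{-1/3}$.
\end{itemize}
\end{definition}

Killip, Kwon, Shao, and Visan \cite[Theorems~1.11 and~1.13]{KKSV} showed that if spacetime bounds fail below the mass $M(Q)$, then there is a minimal-mass blowup solution of type I, II, or III. They assumed spacetime bounds for the mass-critical NLS, which Dodson later proved \cite{D:NLS}. Dodson also settled the defocusing gKdV problem \cite{D:KdV}, using a monotonicity formula of Tao \cite{Tao}.

In the focusing case, Dodson and Gavrus \cite{DG} treated solutions that stay close to $Q$. The full scattering conjecture was recently proved by Zhang, Liu, and Li \cite{ZLL}, and also in \cite{SR}.

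\begin{theorem}[Scattering below the ground state, {\cite[Theorem~1.5]{ZLL}}]\label{T:below}
If $M(u_0)\le m<M(Q)$, then the solution to \eqref{gKdV} is global and $\|u\|_{S(\R)}\le C(m)$.
\end{theorem}

The paper \cite{ZLL} also classifies the solutions of mass $M(Q)$, and \cite{SR} proves soliton resolution up to mass $M(Q)+\delta_0$ for a small constant $\delta_0$. The Liouville theorem of Martel and Merle \cite{MM:Liouville} and their identification of the blowup profile \cite{MM:profile} likewise require the mass to be close to $M(Q)$. The results below have no such smallness hypothesis.

Our first result removes two of the three scenarios.

\begin{theorem}[A single enemy]\label{T:enemy}
Let $u$ be an almost periodic solution to \eqref{gKdV}.
\begin{enumerate}
\item[(i)] Whatever its mass, $u$ is not self-similar.
\item[(ii)] Whatever its mass, if $u$ is global and $N$ is bounded, then $u\in L^\infty_tH^k_x(\R\times\R)$ for every $k$.
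\item[(iii)] If $u$ is as in {\rm(ii)} and $M(u)\le2M(Q)$, then $u$ is soliton-like. Moreover, either $u$ is a soliton or $E(u)>0$.
\end{enumerate}
\end{theorem}

The reduction in \cite{KKSV} concerns one solution of minimal mass. We extend it to all blowup solutions, in the largest possible range of masses.

\begin{theorem}[Reduction to soliton-like solutions]\label{T:reduct}
Let $u:I\times\R\to\R$ be a maximal-lifespan solution to \eqref{gKdV} that blows up forward in time, with
$$
M(u)<\sqrt{6/5}\,M(Q).
$$
Then there are $t_n\to\sup I$, $g_n\in G$, and a soliton-like solution $v$ such that $g_nu(t_n)\wto v(0)$ in $L^2_x$. The solution $v$ is bounded in every $H^k_x$, and either is a soliton or has positive energy.
\end{theorem}

\begin{remark}
Theorem~\ref{T:reduct} fails at mass $\sqrt{6/5}\,M(Q)$. Xu, Yang, and Zhang \cite{XYZ} construct a forward-global solution of this mass whose Fourier transform concentrates in shrinking neighbourhoods of $\pm1$ as $t\to\infty$. Such a solution does not scatter, and all its weak limits modulo $G$ vanish.
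\end{remark}

Theorem~\ref{T:enemy}(iii) rests on the following rigidity statement.

\begin{theorem}[Liouville theorem]\label{T:Liouville}
An almost periodic $H^1_x$ solution to \eqref{gKdV} with $E(u)\le0$ and $M(u)\le2M(Q)$ is a soliton.
\end{theorem}

For singularities in the energy space, this identifies the limit completely.

\begin{theorem}[The blowup profile]\label{T:profile}
Let $u:I\times\R\to\R$ be a maximal-lifespan $H^1_x$ solution with $M(u)\le2M(Q)$. Suppose that $\|u_x(t)\|_2\to\infty$ as $t\to\sup I$, as is always the case when $\sup I<\infty$. Then there are $t_n\to\sup I$, $g_n\in G$, and a sign such that $g_nu(t_n)\wto\pm Q$ in $L^2_x$. If $M(u)<2M(Q)$, the convergence is also strong in $\dot H^1_x$.
\end{theorem}

\begin{remark}
One expects every almost periodic solution to be a soliton. We do not prove this. Soliton-like solutions of positive energy are not excluded here, nor are cascades of mass greater than $2M(Q)$. Also, Theorems~\ref{T:reduct} and~\ref{T:profile} give convergence only along a sequence of times. For masses very close to $M(Q)$, the conclusions of \cite{MM:profile,SR} are stronger.
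\end{remark}

We now describe the rest of the paper and the origin of its methods.

Section~\ref{S:lemmas} collects standard tools. Section~\ref{S:reg} proves that solutions of all three types are smooth. The plan, which is to bound $u$ on an exterior cone and then estimate the high frequencies that escape through it, is taken from \cite[\S2]{ZLL}. See \cite{D:KdV,KTV,LM} for earlier regularity results of this kind.

Section~\ref{S:ss} excludes self-similar solutions by a weighted commutator estimate in the spirit of Froese and Herbst \cite{FH}; compare also \cite{EKPV}. Conservation of energy does not suffice here, because the energy is not coercive above $M(Q)$.

Section~\ref{S:Liouville} proves Theorem~\ref{T:Liouville}. We use the cumulative mass as a coordinate, as in \cite{BL}, and the completed square in \eqref{square} appears in \cite{ZLL}. We combine these with the explicit weight of Lemma~\ref{L:weight}, applied from each end of the mass distribution. Each copy of the weight handles mass up to $M(Q)$, which accounts for the bound $2M(Q)$.

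Section~\ref{S:reduct} proves Theorems~\ref{T:reduct} and~\ref{T:profile} by minimizing the mass among the limits of a given solution. This idea is modelled on \cite{DKM}.

\section{Notation and useful lemmas}\label{S:lemmas}

We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Constants may depend on the almost periodic solution under discussion. The smooth projection $P_{\le K}$ has symbol equal to $1$ for $|\xi|\le K$ and to $0$ for $|\xi|\ge2K$. We set $u_{\le K}:=P_{\le K}u$ and $u_{>K}:=P_{>K}u:=u-u_{\le K}$. On a time interval $J$, let
$$
\|u\|_{X(J)}:=\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^5_xL^{10}_t}+\|u_x\|_{L^\infty_xL^2_t}+\bigl\||\partial_x|^{-1/4}u\bigr\|_{L^4_xL^\infty_t}.
$$

\begin{lemma}[Linear estimates, \cite{KPV}, {\cite[Lemma~2.1]{KKSV}}]\label{L:linear}
If $(\partial_t+\partial_{xxx})u=\partial_xF_1+F_2$ on $J\times\R$ and $t_0\in J$, then
$$
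\|u\|_{X(J)}\lesssim\|u(t_0)\|_2+\|F_1\|_{L^1_xL^2_t}+\|F_2\|_{L^1_tL^2_x}.
$$
\end{lemma}

Smooth solutions obey the local conservation law
\begin{equation}\label{local mass}
\partial_t(u^2)+\partial_x\bigl[(u^2)_{xx}-3u_x^2+\tfrac53u^6\bigr]=0 .
\end{equation}
This gives Kato's identity \cite{Kato}: if $\varphi'\in C^\infty_c$, then
\begin{equation}\label{Kato}
\frac d{dt}\int\varphi u^2\,dx=\int\varphi'''u^2-3\varphi'u_x^2+\tfrac53\varphi'u^6\,dx .
\end{equation}
By approximation, \eqref{Kato} holds in integrated form for all solutions, since the $X$ norm controls the local $L^2_tH^1_x$ and $L^6_{t,x}$ norms.

\begin{lemma}[Weak continuity]\label{L:weak}
Let $u_n$ be solutions on a compact interval $J\ni0$, bounded in $S(J)$, with $u_n(0)\wto\phi$. Then the solution $v$ with data $\phi$ exists on $J$, $u_n(t)\wto v(t)$ for each $t\in J$, and $u_n\to v$ locally in $L^5_{t,x}$.
\end{lemma}

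\begin{proof}
By Lemma~\ref{L:linear}, $u_n$ is bounded in $X(J)$, and by the equation it is weakly equicontinuous in time. So a subsequence converges weakly at each time and, by local smoothing, locally in $L^2_{t,x}$. The local $L^6_{t,x}$ bound upgrades this to local convergence in $L^5_{t,x}$. The limit lies in $L^\infty_tL^2_x\cap S(J)$ and solves \eqref{gKdV} with data $\phi$. It is a solution by Lemma~\ref{L:linear}, and equals $v$ by uniqueness.
\end{proof}

The \emph{normalizations} of an almost periodic solution $u$ are the solutions
$$
u^{[t_0]}(t,x):=N(t_0)^{-1/2}u\bigl(t_0+N(t_0)^{-3}t,\ x(t_0)+N(t_0)^{-1}x\bigr).
$$
Their initial data form a precompact set. By the local theory, they form a precompact subset of $X([-\delta,\delta])$ for some $\delta>0$. Hence the \emph{characteristic interval} $\{|t-t_0|\le\delta N(t_0)^{-3}\}$ lies in $I$, and on it
\begin{equation}\label{constancy}
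N(t)\sim N(t_0),\qquad|x(t)-x(t_0)|\lesssim N(t_0)^{-1}.
\end{equation}
For a self-similar solution, \eqref{constancy} gives $x(t)=x(0+)+O(t^{1/3})$. After a translation we may therefore take $x(t)\equiv0$, and we always do so.

The next lemma is contained in the argument of \cite[\S6]{KKSV}, which uses only almost periodicity and not minimality of the mass. Its last assertion comes from passing to the limit in the bounds for $N$, as at the end of that section.

\begin{lemma}[Limits of normalizations]\label{L:three}
Let $u$ be almost periodic. Every $L^2_x$ limit of a sequence $u^{[t_n]}(0)$ launches an almost periodic solution. Up to the symmetries of the equation, at least one of these solutions is of type {\rm I}, {\rm II}, or {\rm III}. One of them is of type {\rm III} if $N(t)\sim t^{-1/3}$ as $t\to\sup I=\infty$, or if $N(t)\sim(\sup I-t)^{-1/3}$ as $t\to\sup I<\infty$.
\end{lemma}

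\section{Additional regularity}\label{S:reg}

In this section the mass is arbitrary. If $u$ is a global almost periodic solution with $N$ bounded, we rescale so that $N\le1$ and let $\U$ be the family of solutions
$$
u(t_0+t,x(t_0)+x)\quad\text{and}\quad u(t_0-t,x(t_0)-x),\qquad t_0\in\R.
$$
If $u$ is self-similar, we let $\U$ be the family of its normalizations. In both cases each member of $\U$ has $x(0)=0$ and $N(t)\le1$ for $t\ge0$. All estimates below are uniform over $\U$.

\begin{proposition}[Regularity]\label{P:reg}
For every $k$ we have $\sup_{u\in\U}\|u(0)\|_{H^k_x}<\infty$.
\end{proposition}

This contains Theorem~\ref{T:enemy}(ii). We begin with a version of the small data theory to the left of a moving boundary.

\begin{lemma}[Exterior estimate]\label{L:ext}
Let $0\le V\le V_1$ and $1\le T<T'<\infty$, and let $u$ be a solution on $[T,T']$. Within this time slab, set
$$
\Gamma:=\{x+Vt\le0\},\qquad\Lambda:=\{0<x+Vt\le2t^{9/10}\}.
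$$
Then, with a constant depending only on $V_1$ and $M(u)$,
$$
\|u\|_{S(\Gamma)}\lesssim\sup_t\|1_{\Gamma\cup\Lambda}u(t)\|_2+\int_T^{T'}\|1_\Lambda u(t)\|_2\,\frac{dt}t+T^{-1/10}+\|u\|_{S(\Gamma\cup\Lambda)}^5 .
$$
\end{lemma}

\begin{proof}
Let $\chi:=\chi_0((x+Vt)t^{-9/10})$, where $\chi_0$ is smooth, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. Then $w:=\chi u$ solves
$$
(\partial_t+\partial_x^3)w=(V+3\partial_x^2)(\chi_xu)-\partial_x(\chi u^5+3\chi_{xx}u)+(\chi_t-V\chi_x+\chi_{xxx})u+\chi_xu^5 .
$$
Call a term acceptable if it has the form $\partial_xF_1+F_2$, with $\|F_1\|_{L^1_xL^2_t}+\|F_2\|_{L^1_tL^2_x}$ bounded by the right-hand side in the lemma.

The second term is acceptable, since Cauchy--Schwarz on dyadic time intervals gives $\|\chi_{xx}u\|_{L^1_xL^2_t}\lesssim T^{-4/5}$. The third is acceptable since $|\chi_t-V\chi_x|+|\chi_{xxx}|\lesssim t^{-1}1_\Lambda$. So is the fourth, because $\partial_x^{-1}P_{>1}$ has an integrable kernel and
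$$
\|P_{\le1}(\chi_xu^5)\|_{L^1_tL^2_x}\lesssim\|\chi_xu^5\|_{L^1_{t,x}}\lesssim\|t^{-9/10}\|_{L^2([1,\infty))}\|u\|^5_{S(\Lambda)} .
$$

The operator in the first term has symbol $p(\xi)=V-3\xi^2$. Take a smooth partition of unity $1=\beta_-+\beta_0+\beta_+$ with supports in $(-\infty,-1]$, $[-2,2]$, and $[1,\infty)$, and split $p$ into the three pieces $p\,\beta_*(t^{1/5}p)$. The middle piece contributes $O(t^{-11/10})$ in $L^2_x$, so it is acceptable.

Let $\Pi_\pm$ be the sharp Fourier projections onto $\{\pm p>0\}$. They are bounded on $L^5_xL^{10}_t$, uniformly in $V$, because the vector-valued Hilbert transform is. Write the Duhamel formula for $\Pi_+w$ from time $T$, and that for $\Pi_-w$ from time $T'$. Lemma~\ref{L:linear} controls the free evolutions and the acceptable terms. It remains to bound, for $(t,x)\in\Gamma$, the integrals of $(\chi_xu)(s,y)$ over $\{\pm(t-s)\ge0\}$ against the kernels
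$$
\int e^{i\Phi}p\,\beta_\pm(s^{1/5}p)\,d\xi,\qquad\Phi:=(x-y)\xi+(t-s)\xi^3 .
$$
On the relevant supports we have $|p|\gtrsim s^{-1/5}\langle\xi\rangle^2$ and
$$
-\Phi'=(y+Vs)-(x+Vt)+(t-s)p\ge s^{9/10}+|x+Vt|+|t-s|\,|p| .
$$
Thus each integration by parts in $\xi$ gains a factor
$$
s^{1/5}\langle\xi\rangle^{-1}|\Phi'|^{-1}\lesssim\langle\xi\rangle^{-1}(|x|+s+t)^{-1/2}.
$$
As $\|\chi_xu(s)\|_1\lesssim1$, these integrals are $O((|x|+t)^{-10})$. Their $S(\Gamma)$ norm is therefore $O(T^{-1})$.
\end{proof}

\begin{lemma}[Smallness on a cone]\label{L:cone}
There is $V_1$ with the following property. For each $\eps>0$ there is $R\ge1$ such that every $u\in\U$ satisfies
$$
\|u\|_{S(\{t\ge T_0,\ x\le-V_1t\})}\le\eps,\qquad\text{where } T_0:=R/N(0).
$$
\end{lemma}

\begin{proof}
In this proof, $o(1)$ refers to the limit $R\to\infty$. For $t\ge0$, either $t\ge\delta N(t)^{-3}$ or $N(t)\sim N(0)$. Hence $N(t)^{-1}\lesssim N(0)^{-1}+t^{1/3}$. Summing \eqref{constancy} over characteristic intervals and using $N\le1$, we also get $|x(t)|\lesssim N(0)^{-1}+t$. So there is $V_0\ge1$, independent of $R$, with
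$$
|x(t)|\le\tfrac12V_0t\quad\text{and}\quad tN(t)\gtrsim R^{2/3}\qquad\text{for }t\ge T_0 .
$$
By compactness of the normalizations, the restriction of $u$ to $\{t\ge T_0,\ x\le-V_0t\}$ has mass $o(1)$ at each time, and has $S$ norm $o(1)$ on time intervals of any fixed length. We set $V_1:=14V_0+1$.

\emph{Step 1: Dyadic time intervals.} Choose $\eps_0$ small, then $\ell_0$ large, and then $R$ large. Let $T\ge T_0$. We claim that each dyadic subinterval $J$ of $[T,2T]$ of length $\ell\ge\ell_0$ satisfies
$$
\|u\|_{S(J\times(-\infty,x_\ell])}\le\eps_0,\qquad x_\ell:=-2V_0T-10\ell^{9/10}.
$$
For $\ell<2\ell_0$ this was just observed. Suppose it holds for the two halves of $J$. Translate $J$ to $[\ell,2\ell]$ and $x_\ell$ to $0$, and apply Lemma~\ref{L:ext} with $V=0$. Since $x_{\ell/2}-x_\ell\ge2(2\ell)^{9/10}$, the norm in question is at most
$$
C\bigl(o(1)+\ell_0^{-1/10}+(2\eps_0)^5\bigr)\le\eps_0 .
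$$
This proves the claim. In particular,
\begin{equation}\label{block}
\|u\|_{S([T,2T]\times(-\infty,-12V_0T])}\le\eps_0\qquad\text{for all }T\ge T_0 .
\end{equation}

\emph{Step 2: Choice of a speed.} For $V\in[V_1-1,V_1]$, let $\Lambda_V:=\{t\ge T_0,\ 0<x+Vt\le2t^{9/10}\}$. This set lies in $\{x\le-12V_0t\}$. A given point $(t,x)$ belongs to $\Lambda_V$ for a set of $V$ of measure at most $2t^{-1/10}$. We apply Cauchy--Schwarz in $V$ on each interval $[2^jT_0,2^{j+1}T_0]$, use \eqref{block}, and sum in $j$. This gives
$$
\int_{V_1-1}^{V_1}\Bigl(\|u\|^5_{S(\Lambda_V)}+\int_{T_0}^\infty\|1_{\Lambda_V}u(t)\|_2\,\frac{dt}t\Bigr)\,dV\lesssim T_0^{-1/20}.
$$
Pick a $V$ for which the integrand obeys this bound. By Lemma~\ref{L:ext}, the continuous function $Y(T'):=\|u\|_{S(\{T_0\le t\le T',\ x\le-Vt\})}$ satisfies $Y\le o(1)+CY^5$. As $Y(T_0)=0$, it follows that $\sup Y=o(1)$.
\end{proof}

For self-similar solutions, $\U$ is not closed under reflection. The following decay estimate takes the place of that symmetry.

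\begin{lemma}[Decay on the right]\label{L:right}
If $u$ is self-similar, then for every $k$,
$$
m(L):=\sup_{t>0}\int_{x>Lt^{1/3}}u(t)^2\,dx\lesssim_kL^{-k}.
$$
\end{lemma}

\begin{proof}
By compactness, $m(L)\to0$. Let $\varphi(x)=\varphi_0(x/L)$, where $\varphi_0$ increases from $0$ to $1$ on $[1,2]$ and $\sqrt{\varphi_0'}$ is smooth. For $t\le1$, the fundamental theorem of calculus gives
$$
\int\varphi'u^6\le m(L)\bigl\|\sqrt{\varphi'}\,u^2\bigr\|_\infty^2\lesssim m(L)^2\Bigl(\int\varphi'u_x^2+L^{-3}m(L)\Bigr).
$$
For large $L$, the right-hand side of \eqref{Kato} is therefore at most $CL^{-3}m(L)$. Also $\int\varphi u^2\to0$ as $t\to0$. Integrating over $(0,1]$, and doing the same for every rescaling of $u$, we get $m(2L)\lesssim L^{-3}m(L)$. The lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:reg}]
Fix $k$. Let $\eps$ be small depending on $k$, and take $R$ and $T_0$ from Lemma~\ref{L:cone}. Below, $K$ is large and $o(1)$ refers to $K\to\infty$.

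We first note that $e^{T'\partial_x^3}u(T')\wto0$ as $T'\to\infty$. Along sequences with $N(T')\to0$, this follows from frequency localization. Along those with $N(T')\gtrsim1$, it follows from spatial localization and the dispersive estimate. Hence, in the sense of distributions,
\begin{equation}\label{no waste}
u_{>K}(t)=\lim_{T'\to\infty}\int_t^{T'}e^{-(t-s)\partial_x^3}\partial_xP_{>K}F(s)\,ds,
\end{equation}
where $F$ may be either $u^5$ or $F_K:=u^5-(u_{\le K/16})^5$. In both cases $\|F\|_{L^1([s,s+1]\times\R)}\lesssim1$ for $s\ge0$. Moreover,
\begin{equation}\label{FK}
|F_K|\lesssim|u_{>K/16}|\bigl(u^4+u_{>K/16}^4\bigr).
\end{equation}

\emph{Step 1: The cone.} Define the decreasing family of cones
$$
\Gamma_K:=\{t\ge T_0,\ x\le-(V_1+1-K^{-1/2})t\}.
$$
The kernel in \eqref{no waste} has the phase $\Phi$ from the proof of Lemma~\ref{L:ext}. Suppose that $s\ge\max(t,T_0)$ and $(s,y)\notin\Gamma_{K/16}$. Suppose also that either $(t,x)\in\Gamma_K$, or $t=0$ and $x\le K$. The speeds of the two cones differ by $3K^{-1/2}$, so for $|\xi|\ge K$,
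$$
-\Phi'=y-x+3\xi^2(s-t)\gtrsim K^{-1/2}(|x|+s)+\xi^2(s-t).
$$
Each integration by parts gains $|\xi\Phi'|^{-1}$. Thus these $(s,y)$ contribute $O_k(K^{-k}(1+|x|+t)^{-10})$ to \eqref{no waste}. Applying Lemma~\ref{L:linear} to the rest, we get
\begin{align}
\|u_{>K}\|_{S(\Gamma_K)}&\le C\|F\|_{L^1_xL^2_t(\Gamma_{K/16})}+C_kK^{-k},\label{hi cone}\\
\|u_{>K}(0)\|_{L^2(x\le K)}&\le C\|F_K\|_{L^1_xL^2_t([0,T_0]\times\R)}+C\|F_K\|_{L^1_xL^2_t(\Gamma_{K/16})}+C_kK^{-k}.\label{hi zero}
\end{align}
Let $\mathcal B(K):=\sup_\U\|u_{>K}\|_{S(\Gamma_K)}$. Taking $F=u^5$ in \eqref{hi cone} gives $\mathcal B(K)\le\eps$ for large $K$. Taking $F=F_K$ then gives $\mathcal B(K)\le C\eps^4\mathcal B(K/16)+C_kK^{-k}$. If $C\eps^4\le\frac12 16^{-k}$, iteration yields $\mathcal B(K)\lesssim_kK^{-k}$. By \eqref{FK}, the second term on the right of \eqref{hi zero} is $O_k(K^{-k})$.

\emph{Step 2: The slab.} The interval $[0,T_0]$ is covered by $O_R(1)$ characteristic intervals. Indeed, one suffices if $N(0)^2\le\delta/R$, and otherwise $T_0\lesssim_R1$. By compactness, $\|u\|_{X([0,T_0])}\lesssim_R1$ and $\|u_{>\sqrt K}\|_{S([0,T_0])}=o(1)$.

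Let $\mathcal A(K):=\sup_\U\|u_{>K}\|_{X([0,T_0])}$. On the slab, \eqref{FK} and Bernstein's inequality give
\begin{align*}
\|F_K\|_{L^1_xL^2_t}&\lesssim\|u_{>K/16}\|_{L^\infty_xL^2_t}\|u_{\le\sqrt K}\|^4_{L^4_xL^\infty_t}+o(1)\|u_{>K/16}\|_{L^5_xL^{10}_t}\\
&\lesssim_R\bigl(K^{-1}K^{1/2}+o(1)\bigr)\mathcal A(K/16).
\end{align*}
So the right-hand side of \eqref{hi zero} is at most $o(1)\mathcal A(K/16)+C_kK^{-k}$. The same bound holds for $\|u_{>K}(0)\|_{L^2(x\ge K)}$, by reflection in the global case and by Lemma~\ref{L:right} in the self-similar case. One more application of Lemma~\ref{L:linear} gives
$$
\mathcal A(K)\le o(1)\mathcal A(K/16)+C_kK^{-k}.
$$
Hence $\mathcal A(K)\lesssim_kK^{-k}$. As $k$ is arbitrary, the proposition follows.
\end{proof}

\section{The self-similar solution}\label{S:ss}

Here we prove Theorem~\ref{T:enemy}(i). Suppose $u$ is self-similar and write $u(t,x)=t^{-1/6}v(s,y)$, with $s=\log t$ and $y=t^{-1/3}x$. Then
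\begin{equation}\label{ss eq}
v_s+v_{yyy}-\tfrac13yv_y-\tfrac16v=-5v^4v_y .
\end{equation}

\begin{lemma}[Rapid decay]\label{L:Schwartz}
The set $\{v(s):s\in\R\}$ is bounded in the Schwartz class.
\end{lemma}

\begin{proof}
It is bounded in every $H^k$ by Proposition~\ref{P:reg}. So it suffices to show that $\sup_s\int_{|y|>L}v^2\lesssim_rL^{-r}$ for all $r\ge0$ and $L\ge1$. This holds for $r=0$. If it holds for some $r$, then interpolation with the $H^k$ bounds gives
$$
\int_{|x|>L}u^2+u_x^2+u^6\,dx\lesssim t^{-2/3}L^{1/2-r}\qquad\text{for }0<t\le1 .
$$
Integrate \eqref{Kato} over $(0,1]$, with a weight that vanishes for $|x|\le L$ and equals $1$ for $|x|\ge2L$. This yields $\int_{|x|>2L}u(1)^2\lesssim L^{-r-1/2}$. The same holds for all rescalings of $u$, which is the claim for $r+\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:enemy}(i)]
Fix a smooth positive function $a_0$ with $a_0(z)=1$ for $z\ge-1$ and $a_0(z)=1/|z|$ for $z\le-2$. We will choose $\gamma$ large and then $\eps\le1$ small. Put
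$$
a(y):=\gamma a_0(\eps y),\qquad\alpha:=a^2,\qquad f:=v\exp\Bigl(-\int_0^ya\Bigr).
$$
The weight grows only polynomially, so $f(s)$ is bounded in the Schwartz class. Denote $y$-derivatives by primes. Then \eqref{ss eq} becomes $f_s+Bf+aAf=F$, where
\begin{align*}
Af&:=3f''+(\alpha-\tfrac y3)f,\\
Bf&:=f'''+(3\alpha-\tfrac y3)f'+(\tfrac32\alpha'-\tfrac16)f,\\
F&:=-5v^4(f'+af)-3a'f'-a''f .
\end{align*}
Since $A$ is symmetric, pairing the equation with $Af$ gives
\begin{equation}\label{ss id}
\frac12\frac d{ds}\int fAf+\int Bf\,Af+\int a(Af)^2=\int F\,Af .
\end{equation}

Fix a smooth $\psi:\R\to[0,\frac13]$ that vanishes for $y\le-1$ and equals $\frac13$ for $y\ge0$. Integration by parts yields
\begin{align*}
\int Bf\,Af&=\int(\tfrac12-\tfrac{15}2\alpha')(f')^2+\bigl[(1-3\alpha')(\tfrac\alpha2-\tfrac y{18})+\tfrac74\alpha'''\bigr]f^2,\\
-\int\psi fAf&=\int3\psi(f')^2+\bigl[\psi(\tfrac y3-\alpha)-\tfrac32\psi''\bigr]f^2 .
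\end{align*}
Add these two identities. For $y\ge0$ the coefficient of $f^2$ is $\frac\alpha6+\frac y{18}$. On $[-1,0]$ it is at least $\frac{\gamma^2}6-O(1)$. For $y\le-1$ we have $\psi=0$, and $\alpha'$ and $\alpha'''$ tend to zero uniformly as $\eps\to0$. Therefore
\begin{equation}\label{ss pos}
\int Bf\,Af-\int\psi fAf\ge\tfrac1{20}D,\qquad D:=\int(f')^2+(\alpha+|y|)f^2 .
\end{equation}

Note that $\alpha+|y|\ge1$. Lemma~\ref{L:Schwartz} gives $v^8/a\lesssim\gamma^{-1}$, uniformly in $\eps$. Also $\psi^2/a\le\gamma^{-1}$ and $((a')^2+(a'')^2)/a\lesssim\gamma\eps^2$. Hence
$$
\int(F-\psi f)Af\le\int a(Af)^2+\int\frac{(F-\psi f)^2}{4a}\le\int a(Af)^2+C(\gamma^{-1}+\gamma\eps^2)D .
$$
Combining this with \eqref{ss id} and \eqref{ss pos}, for suitable $\gamma$ and $\eps$ we obtain
$$
\frac d{ds}\int fAf\le-\tfrac1{20}D\le-\tfrac1{20}\int f^2 .
$$
The orbit of $v$ is precompact and has positive mass, so $\int f^2$ is bounded below by a positive constant. This is impossible, since $\int fAf$ is bounded on $\R$.
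\end{proof}

\section{The Liouville theorem}\label{S:Liouville}

For an $H^1_x$ solution $u$, define
$$
\theta(t,x):=\frac2{\sqrt3}\int_{-\infty}^xu(t,y)^2\,dy,\qquad\Theta:=\theta(t,+\infty)=\pi\frac{M(u)}{M(Q)} .
$$
For $h\in C^{1,1}$ with compact support in $(0,\Theta)$, consider the weighted centre of mass
$$
X_h(t):=\int x\,h(\theta)u^2\,dx .
$$
Writing $h(\theta)u^2$ as an $x$-derivative and using \eqref{local mass}, we find
\begin{equation}\label{centre}
\dot X_h=\int h(\theta)\bigl[(u^2)_{xx}-3u_x^2+\tfrac53u^6\bigr]\,dx=\int(\tfrac23h''+\tfrac53h)u^6-3hu_x^2\,dx .
\end{equation}
Here and below, weights are evaluated at $\theta(t,x)$. The computation is done for smooth $u$ and $h$, and the resulting identity extends by approximation.

If $hb$ is Lipschitz and $hb^2$ is bounded, then integration by parts gives
\begin{equation}\label{complete}
\int h\,(\sqrt3u_x-bu^3)^2\,dx=\int3hu_x^2+\bigl[(hb)'+hb^2\bigr]u^6\,dx .
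\end{equation}
This identity does not need $h$ to have compact support. Take $h=1$ and $b=\frac1{2(\theta+\sigma)}$, and let $\sigma\downarrow0$. Together with its mirror image, this yields Hardy's inequality
\begin{equation}\label{Hardy}
\int d(\theta)^{-2}u^6\,dx\lesssim\int u_x^2\,dx,\qquad d(\theta):=\min(\theta,\Theta-\theta).
\end{equation}
Taking instead $b=\cot(\theta+\sigma)$ and adding \eqref{centre}, we obtain
\begin{equation}\label{square}
\begin{gathered}
\dot X_h+\int hZ_\sigma^2\,dx=\frac23\int\bigl[h''+\tfrac32\cot(\theta+\sigma)h'+h\bigr]u^6\,dx,\\
\text{where}\quad Z_\sigma:=\sqrt3u_x-u^3\cot(\theta+\sigma).
\end{gathered}
\end{equation}
We now find a nonnegative weight that makes the bracket equal to one.

\begin{lemma}[The weight]\label{L:weight}
For each $L\in(\frac\pi2,\pi]$ there is $\omega\in C^\infty((0,L])$, positive on $(0,L)$, such that $\omega(L)=\omega'(L)=0$ and
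$$
\omega''+\tfrac32\cot\theta\,\omega'+\omega=1,\qquad\int_0^L\omega\,d\theta=L-\tfrac12\sin2L .
$$
\end{lemma}

\begin{proof}
Let $\kappa:=1-\frac12\cos^2L$, and define
$$
H(\theta):=\sqrt{\sin\theta}\,\Bigl(\sqrt{\sin L}\,\cos L-\kappa\int_\theta^L\frac{d\vartheta}{\sqrt{\sin\vartheta}}\Bigr),\qquad\omega:=1-H' .
$$
Then $H<0$ on $(0,L)$, $H(0+)=0$, and $H(L)=\sin L\cos L$. This gives the integral of $\omega$.

We have $H'-\frac12H\cot\theta=\kappa$, and hence
$$
\omega=\tfrac12(\cos^2L-H\cot\theta),\qquad2\sin^2\theta\,H''-\sin\theta\cos\theta\,H'+H=0 .
$$
Differentiating the last identity gives $H'''+\frac32\cot\theta\,H''+H'=0$, which is the equation for $\omega$. If $L<\pi$, the two displayed identities show that $\omega(L)=\omega'(L)=0$. If $L=\pi$, then $H$ extends to a smooth odd function of $\theta-\pi$ with $H'(\pi)=1$, and the same conclusion holds.

Since $H<0$, we have $\omega>0$ on $(0,\frac\pi2]$. On $(\frac\pi2,L)$, put $W:=\cos^2L\tan\theta-H$. Then
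$$
W'-\tfrac12W\cot\theta=\frac{\cos^2L}{\cos^2\theta}-1>0 .
$$
So $W/\sqrt{\sin\theta}$ is increasing, and it tends to $0$ at $L$. Thus $W<0$, and $\omega=\frac12W\cot\theta>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Liouville}]
By \eqref{GN} we have $\Theta\ge\pi$, with equality only for solitons. We assume that $\pi<\Theta\le2\pi$ and seek a contradiction.

Split $u$ at frequency $KN(t)$. By Bernstein's inequality, \eqref{GN}, and compactness,
$$
3\|u_x\|_2^2\le\|u\|_6^6\le CK^2N(t)^2+o_{K\to\infty}(1)\|u_x\|_2^2 .
$$
Spatial localization gives $\|u_x\|_2\gtrsim N(t)$. Hence
\begin{equation}\label{size}
\|u_x(t)\|_2^2\sim\|u(t)\|_6^6\sim N(t)^2 .
\end{equation}

\emph{Step 1: Long intervals.} We claim that there are intervals $[a_n,b_n]\subset I$ with
\begin{equation}\label{long}
N(a_n)^{-1}+N(b_n)^{-1}=o(\tau_n),\qquad\tau_n:=\int_{a_n}^{b_n}\!\!\int u^6\,dx\,dt .
\end{equation}
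Fix $t_0\in I$ and set $\lambda_k:=N(t_k)^{-1}$ and $t_{k+1}:=t_k+\delta\lambda_k^3$. By \eqref{constancy}, $t_k\to\sup I$. If the claim fails, then \eqref{constancy} and \eqref{size} give
$$
\sum_{i\le k\le j}\lambda_k\lesssim\lambda_i+\lambda_j\qquad\text{for all }i<j .
$$
If $\sum\lambda_k<\infty$, then $\sum_{k\ge i}\lambda_k\lesssim\lambda_i$, and so $\sup I-t_i\sim\lambda_i^3$. Otherwise $\sum_{k\le j}\lambda_k\lesssim\lambda_j$ for large $j$, and so $t_j\sim\lambda_j^3\to\infty$. In either case Lemma~\ref{L:three} produces a self-similar solution, contrary to Theorem~\ref{T:enemy}(i). This proves the claim.

Write $\langle Y\rangle_n:=\tau_n^{-1}\int_{a_n}^{b_n}Y(t)\,dt$. By \eqref{constancy}, $|x(b_n)-x(a_n)|\lesssim\tau_n$. Passing to a subsequence, we may assume that $\frac{\sqrt3}2(x(b_n)-x(a_n))/\tau_n$ converges to a number $c$. By compactness,
$$
X_h(t)=\tfrac{\sqrt3}2\,x(t)\int h\,d\theta+O_h\bigl(N(t)^{-1}\bigr).
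$$
Therefore \eqref{long} implies that, for every $h$ as in \eqref{centre},
\begin{equation}\label{speed}
\lim_{n\to\infty}\langle\dot X_h\rangle_n=c\int h\,d\theta .
\end{equation}

\emph{Step 2: A lower bound for $c$.} Given $\eps>0$, choose a logarithmic cutoff $\chi\in C^\infty_c((0,\Theta))$ with $0\le\chi\le1$, with $\chi=1$ where $d(\theta)\ge\eps$, and with $|\chi'|+|\chi''|\le\eps\,d(\theta)^{-2}$. By \eqref{centre}, \eqref{Hardy}, and $E(u)\le0$,
$$
\dot X_\chi\ge(\tfrac53-C\eps)\int u^6-3\int u_x^2\ge(\tfrac23-C\eps)\int u^6 .
$$
Using \eqref{speed} and letting $\eps\to0$, we get
\begin{equation}\label{lower}
c\,\Theta\ge\tfrac23 .
\end{equation}

\emph{Step 3: An upper bound for $c$.} Take $\omega$ from Lemma~\ref{L:weight} with $L=\Theta/2$, and extend it by zero beyond $L$. For small $\sigma>0$, let $h(\theta):=\chi(\theta)\omega(\theta+\sigma)$. As $\omega$ vanishes to second order at $L$, the identity \eqref{square} applies, even when $L=\pi$. With \eqref{Hardy}, it gives
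$$
\dot X_h+\int hZ_\sigma^2\le\frac23\int_{\theta<L}u^6+C_\sigma\eps\int u^6 .
$$
The right-hand side of \eqref{centre} is unchanged if we replace $u(x)$ by $u(-x)$ and $h$ by $\tilde h(\theta):=h(\Theta-\theta)$. Hence also
$$
\dot X_{\tilde h}\le\frac23\int_{\theta>L}u^6+C_\sigma\eps\int u^6 .
$$
Add the two inequalities, use \eqref{speed}, and let $\eps\to0$ and then $\sigma\to0$. If $J$ is a compact subinterval of $(0,L)$, then $|Z_\sigma-Z_0|\lesssim_J\sigma|u|^3$ on $\{\theta\in J\}$. We thus obtain
\begin{equation}\label{upper}
c\,(\Theta-\sin\Theta)+\limsup_{n\to\infty}\Bigl\langle\int_{\theta\in J}\omega Z_0^2\,dx\Bigr\rangle_n\le\tfrac23 .
\end{equation}
If $\pi<\Theta<2\pi$, then $\sin\Theta<0$, and \eqref{upper} contradicts \eqref{lower}.

\emph{Step 4: The case $\Theta=2\pi$.} Now \eqref{lower} forces the $\limsup$ in \eqref{upper} to vanish for every $J$. So there are times $s_n$ at which
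$$
\int_{1/n\le\theta\le\pi-1/n}Z_0^2\,dx\le\tfrac1nN(s_n)^2 .
$$
By compactness and \eqref{size}, a subsequence of $u^{[s_n]}(0)$ converges in $L^2_x$ and weakly in $H^1_x$, hence uniformly. The limit $\phi$ has mass $2M(Q)$. In terms of its own mass coordinate $\theta$, it satisfies $\sqrt3\phi'=\phi^3\cot\theta$ on the interval $\{0<\theta<\pi\}$.

This says that $\phi^2/\sin\theta$ is constant there, so $\theta_x$ is a constant multiple of $\sin\theta$. A solution of this differential equation cannot reach $\pi$ at a finite value of $x$. This contradicts $\theta(+\infty)=2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:enemy}(iii)]
By part (ii), $u$ is bounded in $H^2_x$. If $E(u)\le0$, then $u$ is a soliton by Theorem~\ref{T:Liouville}. Suppose $E(u)>0$. If $N(t_n)\to0$ along some sequence, then compactness and the $H^2_x$ bound give $\|u_x(t_n)\|_2\to0$, contradicting conservation of energy. Thus $N\sim1$, and we may take $N\equiv1$.
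\end{proof}

\section{Reduction to soliton-like solutions}\label{S:reduct}

Given a maximal-lifespan solution $u:I\times\R\to\R$, let $\W$ be the set of weak $L^2_x$ limits of sequences $g_nu(t_n)$ with $g_n\in G$ and $t_n\to\sup I$. This set is invariant under $G$. It is weakly closed, because the weak topology is metrizable on bounded sets.

\begin{lemma}[Minimal limits]\label{L:min}
Let $\Omega$ be a nonempty subset of $\W\setminus\{0\}$. Suppose that $\Omega$ is invariant under the flow, and that every sequence in $\Omega$ has a subsequence converging weakly modulo $G$ to an element of $\Omega$. Then some element of $\Omega$ launches an almost periodic solution.
\end{lemma}

\begin{proof}
By weak lower semicontinuity, the mass attains its infimum on $\Omega$ at some $\phi$. Any sequence in the orbit of $\phi$ has a subsequence converging weakly modulo $G$ to an element of $\Omega$. The limit has mass at least $M(\phi)$, so the convergence is strong. Thus the orbit is precompact modulo $G$.
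\end{proof}

\subsection{Finite-mass solutions}
The next statement replaces the Palais--Smale condition of \cite{KKSV}. It is the only place where the constant $\sqrt{6/5}$ is needed.

\begin{proposition}[Weak compactness of blowup data]\label{P:PS}
Let $u_n$ be maximal-lifespan solutions with $\sup_nM(u_n)<\sqrt{6/5}\,M(Q)$. Suppose that their $S$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity. Then a subsequence of $u_n(0)$ converges weakly modulo $G$ to the initial data of a solution that blows up in both time directions.
\end{proposition}

\begin{proof}
Apply the Airy profile decomposition of Shao \cite{Shao}, in the form \cite[Lemma~2.4]{KKSV}:
$$
u_n(0)=\sum_{j\le J}g_n^je^{-t_n^j\partial_x^3}\operatorname{Re}\bigl(e^{ix\xi_n^j\lambda_n^j}\phi^j\bigr)+w_n^J .
$$
The masses decouple, the parameters are asymptotically orthogonal, and the free evolution of $w_n^J$ tends to zero in $S(\R)$ as $n\to\infty$ and then $J\to\infty$. For each $j$, either $\xi_n^j\lambda_n^j\to\infty$ or $\xi_n^j\equiv0$. In the second case we may assume that $t_n^j\equiv0$ or $t_n^j\to\pm\infty$.

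We use the following fact, which is what the argument for Case~II of \cite[Proposition~5.1]{KKSV} establishes. If each nonlinear profile is bounded in $S$ on a time interval containing $0$, uniformly for large $n$, then so is $u_n$. That argument is written on $\R$, but it applies unchanged on a half-line. It needs only the profile bounds, the small data theory, decoupling \cite[Lemma~2.6]{KKSV}, and stability \cite[Theorem~3.1]{KKSV}.

A profile with $\xi_n^j\lambda_n^j\to\infty$ carries asymptotic mass $\frac12M(\phi^j)$, so $M(\phi^j)<2\sqrt{6/5}\,M(Q)$. Under this condition, \cite[Theorem~4.1]{KKSV} bounds the nonlinear profile in $S(\R)$. The NLS hypothesis of that theorem holds by \cite{D:NLS}. Nonlinear profiles with $\xi_n^j\equiv0$ and mass less than $M(Q)$ are bounded by Theorem~\ref{T:below}.

Hence some profile, say the first, has $\xi_n^1\equiv0$ and mass at least $M(Q)$. By mass decoupling it is the only one, so its nonlinear profile must be unbounded on both half-lines. This excludes $t_n^1\to\pm\infty$. Thus $t_n^1\equiv0$, and the solution with data $\operatorname{Re}\phi^1$ blows up in both directions.

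Finally, apply $(g_n^1)^{-1}$ to the decomposition. The other profiles tend weakly to zero by orthogonality. So any weak limit of $(g_n^1)^{-1}u_n(0)-\operatorname{Re}\phi^1$ is a weak limit of $(g_n^1)^{-1}w_n^J$ for every $J$. Its free evolution then has zero $S$ norm, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:reduct}]
Let $\Omega$ consist of those elements of $\W$ whose solutions blow up in both directions. By Proposition~\ref{P:PS}, $\Omega$ is nonempty and has the compactness property required in Lemma~\ref{L:min}.

To check invariance, suppose $g_nu(t_n)\wto\phi\in\Omega$. Let $u_n$ and $v$ be the solutions with data $g_nu(t_n)$ and $\phi$, and let $J\ni0$ be a compact subinterval of the lifespan of $v$. By Theorem~\ref{T:below}, $M(\phi)\ge M(Q)$, and so
$$
M(u_n(0)-\phi)\to M(u)-M(\phi)<M(Q).
$$
The solutions $w_n$ with data $u_n(0)-\phi$ are thus bounded in $S(\R)$ for large $n$. By Lemma~\ref{L:weak}, they tend to zero locally in $L^5_{t,x}$. Approximating $v$ in $S(J)$ by test functions, we get $\|vw_n\|_{L^{5/2}_xL^5_t(J\times\R)}\to0$. By H\"older's inequality,
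$$
\|(v+w_n)^5-v^5-w_n^5\|_{L^1_xL^2_t(J\times\R)}\to0 .
$$
So $v+w_n$ is bounded in $S(J)$, has the same data as $u_n$, and solves \eqref{gKdV} up to the derivative of a term tending to zero in $L^1_xL^2_t$. By stability (\cite[Theorem~3.1]{KKSV} or \cite[Lemma~2.3]{ZLL}), $u_n$ exists on $J$ and is bounded in $S(J)$ for large $n$.

Lemma~\ref{L:weak} now gives $u_n(t)\wto v(t)$ for $t\in J$. We have $u_n(t)=g_nu(t_n')$, where the $S$ norm of $u$ between $t_n$ and $t_n'$ is bounded. As $u$ blows up forward in time, $t_n'\to\sup I$. Hence $v(t)\in\Omega$.

By Lemma~\ref{L:min}, $\W$ contains the orbit of an almost periodic solution, and therefore the limits of its normalizations. Lemma~\ref{L:three} and Theorem~\ref{T:enemy}(i) show that one of these limit solutions is global with $N$ bounded. Parts (ii) and (iii) of Theorem~\ref{T:enemy} finish the proof.
\end{proof}

\subsection{Finite-energy solutions}

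\begin{proof}[Proof of Theorem~\ref{T:profile}]
Let $\Omega$ consist of the nonzero $\phi\in\W\cap H^1_x$ with $E(\phi)\le0$.

Consider a sequence $f_n$ that is bounded in $L^2_x$, with $\|f_n'\|_2=1$ and $\limsup E(f_n)\le0$. Along a subsequence, the profile decomposition in $H^1_x$ \cite{HK} provides weak limits $\phi^j$ of translates of $f_n$ such that
$$
\sum_j\|\partial_x\phi^j\|_2^2\le1\quad\text{and}\quad\sum_j\|\phi^j\|_6^6=\lim_{n\to\infty}\|f_n\|_6^6\ge3 .
$$
So some nonzero $\phi^j$ has $E(\phi^j)\le0$. This applies to rescalings of $u(t_n)$ with $t_n\to\sup I$, and to rescalings of any sequence in $\Omega$. Thus $\Omega$ is nonempty and has the compactness property required in Lemma~\ref{L:min}.

Next, suppose that $f_n=g_nu(t_n)\wto\phi\in\Omega$, with $t_n\to\sup I$ and $M(u)-M(\phi)<M(Q)$. By \eqref{GN}, there is $\nu>0$, depending only on the masses, such that for large $n$,
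$$
\|f_n-\phi\|_6^6\le3(1-\nu)\|f_n'-\phi'\|_2^2 .
$$
On the other hand, $\|f_n\|_6^6=(3+o(1))\|f_n'\|_2^2$, because $E(u)/\|u_x(t_n)\|_2^2\to0$. The triangle inequality now gives
\begin{equation}\label{H1 bound}
\limsup_{n\to\infty}\|f_n'\|_2\lesssim_\nu\|\phi'\|_2 .
\end{equation}

By \eqref{H1 bound} and the $H^1_x$ local theory, the solutions with data $f_n$ are bounded in $S$ on $\{|t|\le c_\nu\|\phi'\|_2^{-3}\}$. In the original variables, this interval has length tending to zero. By Lemma~\ref{L:weak}, the solution with data $\phi$ therefore stays in $\Omega$ for these times. Iterating, we see that its whole orbit lies in $\Omega$.

Suppose that every element of $\Omega$ had mass greater than $M(Q)$. Since $M(u)\le2M(Q)$, the preceding argument would show that $\Omega$ is invariant. Lemma~\ref{L:min} would then give an almost periodic solution with nonpositive energy and mass in $(M(Q),2M(Q)]$, contrary to Theorem~\ref{T:Liouville}. So $\Omega$ has an element of mass $M(Q)$, and hence contains $Q$ or $-Q$.

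Finally, let $M(u)<2M(Q)$ and $f_n=g_nu(t_n)\wto\pm Q$. Then \eqref{H1 bound} applies, so $f_n$ is bounded in $H^1_x$ and $E(f_n)\to0=E(Q)$. By the Brezis--Lieb lemma, $E(f_n\mp Q)\to0$. The mass of $f_n\mp Q$ tends to $M(u)-M(Q)<M(Q)$, so \eqref{GN} gives $\|f_n'\mp Q'\|_2\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} R. Benguria and M. Loss, \emph{Connection between the Lieb--Thirring conjecture for Schr\"odinger operators and an isoperimetric problem for ovals on the plane}, Contemp. Math. \textbf{362} (2004), 53--61.

\bibitem{D:NLS} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

\bibitem{D:KdV} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation}, Ann. PDE \textbf{3} (2017), Paper 5.

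\bibitem{DG} B. Dodson and C. Gavrus, \emph{Instability of the soliton for the focusing, mass-critical generalized KdV equation}, arXiv:2012.00929.

\bibitem{DKM} T. Duyckaerts, C. Kenig, and F. Merle, \emph{Profiles for bounded solutions of dispersive equations, with applications to energy-critical wave and Schr\"odinger equations}, Commun. Pure Appl. Anal. \textbf{14} (2015), 1275--1326.

\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce, and L. Vega, \emph{On uniqueness properties of solutions of the $k$-generalized KdV equations}, J. Funct. Anal. \textbf{244} (2007), 504--535.

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.

\bibitem{HK} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005), 2815--2828.

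\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. \textbf{8} (1983), 93--128.

\bibitem{KPV} C. Kenig, G. Ponce, and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. \textbf{46} (1993), 527--620.

\bibitem{KKSV} R. Killip, S. Kwon, S. Shao, and M. Visan, \emph{On the mass-critical generalized KdV equation}, Discrete Contin. Dyn. Syst. \textbf{32} (2012), 191--221.

\bibitem{KTV} R. Killip, T. Tao, and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{LM} C. Laurent and Y. Martel, \emph{Smoothness and exponential decay of $L^2$-compact solutions of the generalized KdV equations}, Comm. Partial Differential Equations \textbf{28} (2003), 2093--2107.

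\bibitem{MM:Liouville} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg--de Vries equation}, J. Math. Pures Appl. \textbf{79} (2000), 339--425.

\bibitem{MM:profile} Y. Martel and F. Merle, \emph{Stability of blow-up profile and lower bounds for blow-up rate for the critical generalized KdV equation}, Ann. of Math. \textbf{155} (2002), 235--280.

\bibitem{Shao} S. Shao, \emph{The linear profile decomposition for the Airy equation and the existence of maximizers for the Airy Strichartz inequality}, Anal. PDE \textbf{2} (2009), 83--117.

\bibitem{Tao} T. Tao, \emph{Two remarks on the generalised Korteweg--de Vries equation}, Discrete Contin. Dyn. Syst. \textbf{18} (2007), 1--14.

\bibitem{W} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.

\bibitem{XYZ} F. Xu, B. Yang, and L. Zhang, \emph{Failure of strong soliton resolution for the focusing mass-critical gKdV equation}, arXiv:2612.47839.

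\bibitem{ZLL} L. Zhang, B. Liu, and X. Li, \emph{Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation}, arXiv:2612.38846.

\bibitem{SR} \emph{Scattering and soliton resolution for the $L^2$-critical gKdV equation below and near the ground-state mass}, arXiv:2612.48745.

\end{thebibliography}

\end{document}
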